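\documentclass[amsmath,amssymb,aps,onecolumn]{revtex4-1}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\qed}{\hfill$\square$}
\begin{document}

\title{Long-time transport through a spin chain between interacting polarized baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a finite XXZ chain placed between two oppositely polarized XXZ baths. Simulations of this model suggested that strong bath interactions create a diffusive phase. We prove that this phase does not survive at long times. When the bath interaction exceeds the hopping, the magnetization transferred up to time $t$ is $O(\ln t)$, for every interaction, length and initial state of the central chain. At the triple point of the proposed phase diagram, where the whole chain is isotropic, we prove matching upper and lower bounds of order $\sqrt{t\ln t}$. This case includes the domain wall of the Heisenberg chain, for which logarithmically enhanced diffusion had been conjectured.
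\end{abstract}

\maketitle

\section{Introduction}

How a many-body system carries a current far from equilibrium is a basic question of quantum statistical mechanics, and the XXZ chain is its standard test case. With Markovian driving at maximal bias, the chain passes from a ballistic to an insulating phase as its interaction grows \cite{Prosen}. Similar behavior was found when the driving is replaced by polarized non-interacting leads \cite{MGS}.

Reisons, Mascarenhas and Savona extended this setting to interacting baths \cite{RMS}. From matrix-product-state simulations they conjectured an additional phase, subdiffusive with an algebraically decaying current, where the bath interaction exceeds both the hopping and the system interaction. They placed the triple point of their diagram at the isotropic chain.

The homogeneous version of the problem is the melting of a domain wall. Hydrodynamics gives its ballistic profile in the easy-plane regime \cite{CDV}, while numerics and the Bethe ansatz indicate a frozen wall in the easy-axis regime \cite{Gobert,MC}. The isotropic case has been disputed. Early simulations gave a transfer close to $t^{3/5}$ \cite{Gobert,LZP}. Later simulations \cite{MMK,MPP}, the exact return probability \cite{Stephan} and the classical Landau--Lifshitz equation \cite{GMI,MPP} pointed to diffusion, possibly with a logarithmic correction, and logarithmically enhanced diffusion is the standing conjecture \cite{BGI}. Transport exponents have recently been derived microscopically at infinite temperature (see \cite{Takasan} and references therein). Those results concern equilibrium correlations of the homogeneous chain and do not apply to polarized baths.

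In this work we disprove the conjectured phase as a long-time statement, without assuming that the full chain is integrable. We also determine the growth law at the triple point up to constant factors. We know of no earlier proof of either result.

\section{Model}

A system of $N_S$ spins lies between two baths of $N_B$ spins, with
\begin{equation}
H=\sum_x J(X_xX_{x+1}+Y_xY_{x+1})+U_xZ_xZ_{x+1},\qquad J>0 .
\end{equation}
Here $U_x=U_S$ on the bonds inside the system and $U_x=U_B$ on all others. One bath starts with all spins up and the other with all spins down. The initial state of the system is arbitrary, and by linearity we take it pure.

We number the sites of the up bath $x=1,2,\dots$ away from its junction, so the system occupies $-N_S<x\le0$. We call a down spin a particle, $n_x=(1-Z_x)/2$. The first bath thus starts empty and the second full. If $Q$ is the spin current out of the first bath, the transferred magnetization is
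\begin{equation}
\Delta Z(t)=\int_0^tQ\,dt'=2\langle N\rangle_t,\qquad N=\sum_{x\ge1}n_x .
\end{equation}
Transport is classified by $\Delta Z\propto t^\delta$. A current $Q\propto t^{-\alpha}$ with $\alpha<1$ gives $\delta=1-\alpha$.

We set $2J=1$. Let $w_x=(1-Z_xZ_{x+1})/2$ and $T_x=(X_xX_{x+1}+Y_xY_{x+1})/2$. Complex conjugation reverses time, and rotating every other spin by $\pi$ about $z$ reverses the sign of $T_x$. Both operations leave the initial bath states unchanged. We may therefore take $\psi(t)=e^{-iKt}\psi_0$, with
\begin{equation}
K=\sum_xh_x,\qquad h_x=u\,w_x-T_x,\qquad u=|U_B|/J .
\end{equation}
Inside the system $u$ is replaced by $\operatorname{sgn}(U_B)U_S/J$. We consider $u\ge1$, so the bath bonds are nonnegative, and we add constants to make the system bonds nonnegative too. Only bonds touching the system carry energy initially. Hence
\begin{equation}
\langle K\rangle\le C\mathcal E,\qquad \mathcal E=(1+N_S)(1+|U_S|/J).
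\end{equation}
Throughout, $C$ and $c$ are positive constants depending only on $u$, and $O(\cdot)$ refers to the norm.

We use the Lieb--Robinson bound \cite{LR} in the following form. For bounded nearest-neighbor couplings and arbitrary on-site terms, $\|[A(t),B]\|\le C\|A\|\|B\|e^{v|t|-d}$ when $A$ and $B$ act on sites or bonds a distance $d$ apart. Counting the system as one site makes $C$ and $v$ independent of $N_S$ and $U_S$. Fix $t$, and let $L=\lceil C(1+t)\rceil$ with $C$ large enough. Duhamel's formula has two consequences.
\begin{itemize}
\item[(L1)] Cutting the baths after $L$ sites, and attaching any term of norm $O(1)$ to the last site, changes $\int_0^tQ$ by $O(1)$.
\item[(L2)] In the cut chain with nothing attached, the two end spins keep their initial values up to time $t$, with an error $O(e^{-t})$ in the state.
\end{itemize}
All results are for $N_B\ge L$, which includes infinite baths.

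\section{Phase Diagram}

Our first result covers the whole region of strong bath interactions.

\begin{theorem}\label{t1}
If $|U_B|>J$, then for all $U_S$, $N_S$ and $t\ge0$,
\[ 0\le\Delta Z(t)\le C\,\mathcal E\,\ln(2+t). \]
\end{theorem}

Thus $\delta=0$ on both sides of the line $U_S=U_B$ and on the line itself. There is no diffusion, no subdiffusion with a positive exponent, and no law $Q\propto t^{-\alpha}$ with $\alpha<1$. The current averaged over $[t,2t]$ is $O(\mathcal E\ln t/t)$. Current oscillations and decays with $\alpha\ge1$ are not excluded. The bound becomes restrictive for $t\gg N_S\ln N_S$, whereas the fits of Ref.~\cite{RMS} use times of order $N_S$. It is therefore compatible with those data, but any exponent $\alpha<1$ fitted there describes a transient.

Our second result concerns the triple point.

\begin{theorem}\label{t2}
If $U_S=U_B=\pm J$, there are absolute constants $c,C>0$ and a time $t_0(N_S)$ such that
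\[ c\sqrt{t\ln t}\le\Delta Z(t)\le C\sqrt{t\ln t}\qquad\text{for all }t\ge t_0(N_S). \]
\end{theorem}

The case $N_S=0$ is the ordinary domain wall. The theorem excludes both plain diffusion and $t^{3/5}$.

On the rest of the line $|U_B|=J$, energy conservation alone excludes ballistic transport. We record this elementary bound because we need it later.

\begin{proposition}\label{p1}
If $|U_B|=J$, then $\sum_{x>\ell}\langle n_x\rangle_t\le C\mathcal E t^2/\ell^2$ for every integer $\ell\ge1$. The same holds for the holes in the other bath. In particular, $\Delta Z(t)\le C(1+\mathcal E^{1/3}t^{2/3})$ for every $U_S$.
\end{proposition}

\emph{Proof.} In the bath $h_x^2=2h_x$, so the particle current obeys $|\langle i[h_x,n_{x+1}]\rangle|\le(8\langle h_x\rangle\langle n_{x+1}\rangle)^{1/2}$. Put $f_x=\min(1,(x-1)/\ell)$ and $y=\sum_{x\ge1}f_x^2\langle n_x\rangle$. Since $0\le f_{x+1}^2-f_x^2\le2f_{x+1}/\ell$, the Cauchy--Schwarz inequality gives $|\dot y|\le C\sqrt{\mathcal Ey}/\ell$. Integrate from $y(0)=0$. For the last claim take $\ell=\lceil(\mathcal Et^2)^{1/3}\rceil$. \qed

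The proofs of both theorems send an auxiliary \emph{carrier} along the chain, one gate per site, and telescope a relation of Sutherland type \cite{Sutherland,Faddeev}. The carrier picture comes from box-ball systems \cite{BBS}. Our additions are the registers attached to the carrier and the estimates on them.

\section{Strong Bath Interactions}

We prove Theorem~\ref{t1}. Write $u=(q+q^{-1})/2$ with $0<q<1$, and put $\zeta=(q^{-1}-q)/2$. By (L1) we may cut the baths and add a field at the end of the first one:
\begin{equation}
K=\sum_{x=1}^{L-1}h_x+\zeta n_L+V+K_R .
\end{equation}
We use only that the junction term $V\ge0$ is bounded and touches the bath only at site $1$, and that $K_R\ge0$ does not touch the bath.

Energy limits the number of domains in the bath, but not their size. The carrier will record the long domains as a word. The bulk dynamics nearly conserves this word, and the junction can edit only its last letters. To fill the bath, the word must cross a bottleneck that costs too much energy. The word is a finite-$u$ analogue of the frozen pattern of the $u=\infty$ chain \cite{Frozen}.

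\emph{The carrier.} Fix an integer $s\ge\max(2,\ln L)$. The carrier holds a load $j\in\{0,\dots,2s\}$ and a word in the free group on two letters $\mathsf a,\mathsf b$. Let $\hat a,\hat b$ be the unitaries that multiply the word on the right by these letters. Define
\[
\gamma_m=\begin{cases}q^m\hat a,&0\le m\le s,\\ q^{2s+1-m}\hat b^\dagger,&s<m\le2s+1,\end{cases}
\qquad d_m=(1-\|\gamma_m\|^2)^{1/2},
\]
so that $d_0=d_{2s+1}=0$. The unitary gate $G_x$ acts on the states $|j,n_x\rangle$ by
\begin{equation}\label{gate}
G|m,0\rangle=\gamma_m|m,0\rangle+d_m|m-1,1\rangle,\qquad
G|m-1,1\rangle=d_m|m,0\rangle-\gamma_m^\dagger|m-1,1\rangle .
\end{equation}
At low load this is, up to a spin flip, the oscillator representation of $SU_q(2)$ \cite{Quantum}. Set $M=\epsilon\zeta(nG+Gn-G)$, with $\epsilon=1$ for $j+n\le s$ and $\epsilon=-1$ otherwise.

\begin{lemma}\label{l1}
$[h_x,G_xG_{x+1}]=G_xM_{x+1}-M_xG_{x+1}+O(q^s)$.
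\end{lemma}

\emph{Proof.} Both sides conserve $m=j+n_x+n_{x+1}$, and the sector $m$ involves only $\gamma_{m-1}$ and $\gamma_m$. For $m=0$ and $m=2s+2$ both sides vanish. In the other sectors with $m\ne s+1$, the sign $\epsilon$ is constant and $\gamma_m=r\gamma_{m-1}$ with $r=q^\epsilon$. Substituting (\ref{gate}) at load $m-1$ gives
\[ G_xG_{x+1}\big(|01\rangle-r|10\rangle\big)=|10\rangle-r|01\rangle , \]
with the carrier unchanged. The operators $h_x\pm\epsilon\zeta(n_{x+1}-n_x)$ equal $2u$ times the projectors on these two vectors. By unitarity $G_xG_{x+1}$ intertwines them, which is the claim without error.

For $m=s+1$ we have $M=O(q^s)$, and each gate is within $O(q^s)$ of a spin flip with the load adjusted. The product of the two flips commutes with $h_x$. \qed

Define the isometry $\W\psi=G_1\cdots G_L\,|j=0,\mathsf a^{-L}\rangle\psi$. Sum Lemma~\ref{l1} over the bonds, use $\epsilon=1$ at site $L$, and note that $V$ commutes with $G_2,\dots,G_L$. This gives
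\begin{equation}\label{inter}
\W K=(K'+B)\W+O(Lq^s),
\end{equation}
where $K'=\sum_{x=1}^{L-1}h_x+\zeta(1-n_L)+K_R$ does not act on the carrier, and
\[ B=\epsilon\zeta(n_1+G_1n_1G_1^\dagger-1)+G_1VG_1^\dagger . \]
The operator $B$ is Hermitian and bounded, and multiplies the word by at most two letters.

\emph{The bottleneck.} For $1\le k\le L$, let $\pi_k$ project on the reduced words that begin with $\mathsf a^{-k}$. In the Cayley tree of the free group, the only edge leaving this set joins $\mathsf a^{-k}$ to $\mathsf a^{-k+1}$. Therefore
\begin{equation}\label{edge}
[\pi_k,B]=[\pi_k,B]\,\partial_k ,
\end{equation}
where $\partial_k$ projects on the words within distance two of $\mathsf a^{-k}$.

To leave the set from $\mathsf a^{-L}$, the carrier must write $\mathsf a$ at least $L-k+1$ times. It writes $\mathsf a$ only at empty sites, so it cannot leave if $N\ge k$. Moreover, $\pi_k\W$ maps different values of $N$ to orthogonal subspaces, because the gates conserve $j+N$. On the empty bath the final word is the identity. Hence
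\begin{equation}\label{detect}
\|1_{N\ge k}\psi\|\le\|\pi_k\W\psi\|\quad\text{for all }\psi,\qquad \pi_k\W\psi_0=0 .
\end{equation}

\begin{lemma}\label{l2}
There is $C_0$ such that $\|\partial_k\W\,1_{K\le E}\|\le Cq^s$ whenever $E\ge0$ and $k\ge C_0s(1+E)$.
\end{lemma}

\emph{Proof.} Split a bath configuration $\sigma$ into maximal runs of equal spins, of lengths $\ell_i$, and put $\Phi(\sigma)=\sum_i\min(\ell_i,s)$.

\emph{Step 1: low energy implies small $\Phi$.} Let $W=\sum_{x=1}^{L-1}w_x$, so that $\Phi\le s(W+1)$. Note that $\Phi$ counts the bath sites covered by the intervals $[y,y+s-1]$, where $y$ ranges over the first sites of the runs. A hop on $(x,x+1)$ keeps a run starting at $x+1$ and can toggle only those starting at $x$ and $x+2$. It therefore changes $\Phi$ by at most $2$. Similarly, a flip of site $1$ changes $\Phi$ by at most $1$.

We use an Agmon-type weight $F=e^{\mu\Phi}$, with $\mu>0$ and $\cosh2\mu<u$. The Hermitian part of $FT_xF^{-1}$ is at most $\cosh(2\mu)w_x$. Also $\|FVF^{-1}\|\le e^{2\mu}\|V\|$, and $F$ commutes with $K_R$. Thus $\operatorname{Re}FKF^{-1}\ge cW-C$.

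Let $\psi$ maximize $\|F\psi\|$ among unit vectors in the range of $1_{K\le E}$, and put $\chi=F\psi$. Then $1_{K\le E}F^2\psi=\|\chi\|^2\psi$, so
\[ \langle\chi,FKF^{-1}\chi\rangle=\langle F^2\psi,K\psi\rangle\le E\|\chi\|^2 . \]
It follows that $\langle\chi,\Phi\chi\rangle\le Cs(1+E)\|\chi\|^2$. Jensen's inequality applied to $1=\langle\chi,e^{-2\mu\Phi}\chi\rangle$ now gives
\begin{equation}\label{agmon}
\|e^{\mu\Phi}1_{K\le E}\|\le e^{Cs(1+E)} .
\end{equation}

\emph{Step 2: small $\Phi$ avoids the bottleneck.} For a fixed input $\sigma$, different paths of the load leave orthogonal output configurations. The carrier therefore follows a Markov chain, with probabilities $\|\gamma_m\|^2$ and $d_m^2$. Call a step regular if it writes $\mathsf a$ or $\mathsf b$, as opposed to an inverse letter or nothing. Let $D$ count the other steps. The sum of the exponents in the final word is at least $-2D$. On the range of $\partial_k$ this sum is at most $2-k$, which forces $D\ge k/2-1$.

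In an empty run, each step lowers a nonzero load with probability at least $1-q^2$, and all steps at load $0$ are regular. The same holds in an occupied run, with the load rising to $2s$. Conditionally on the past, a run thus contributes to $D$ at most its length, and stochastically at most a sum of $2s$ independent geometric variables $\tau$ with $\mathbb E\,q^{-\tau}=(1+q)/q$. Hence $\mathbb E\,q^{-D}\le(2/q)^{2\Phi(\sigma)}$, and
\[ \|\partial_k\W|\sigma\rangle\|\le q^{k/4-1/2}(2/q)^{\Phi(\sigma)} . \]

Next, $\vartheta=\sum_{\ell=1}^Le^{-2\min(\ell,s)}\le(e^2-1)^{-1}+Le^{-2s}<1/3$. Summing over the first spin and the run lengths gives $\sum_\sigma e^{-2\Phi(\sigma)}\le2\sum_{r\ge1}\vartheta^r\le1$. At most $e^{2p}$ configurations therefore have $\Phi\le p$. By the Cauchy--Schwarz inequality,
\[ \|\partial_k\W\,1_{\Phi\le p}\|\le q^{k/4-1/2}(2e/q)^p . \]
Take $p=\lambda k$ with $(2e/q)^\lambda=q^{-1/8}$, and use (\ref{agmon}) for $\Phi>p$. The norm in the lemma is at most $q^{k/8-1/2}+e^{-\mu\lambda k+Cs(1+E)}$, which suffices for large $C_0$. \qed

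\emph{Proof of Theorem~\ref{t1}.} For $C_0s\le k\le L$ put $E_k=k/(C_0s)-1$. Split $\psi_0=\psi_<+\psi_>$ into its parts with $K\le E_k$ and $K>E_k$, and let $p_k=\|\psi_>\|^2$. By (\ref{inter}), (\ref{edge}) and Lemma~\ref{l2}, the vector $\pi_k\W\psi_<(t)$ solves the Schr\"odinger equation for $K'+B$ with a source of norm $O(Lq^s)$. By (\ref{detect}) its initial norm is at most $\sqrt{p_k}$. Adding $\psi_>(t)$ gives
\[ \|1_{N\ge k}\psi(t)\|\le2\sqrt{p_k}+CtLq^s . \]
Since $K\ge0$, we have $\sum_kp_k\le1+C_0s\langle K\rangle$. Squaring and summing over $k$, and bounding each term with $k<C_0s$ by $1$, yields
\[ \langle N\rangle_t\le Cs(1+\langle K\rangle)+Ct^2L^3q^{2s}. \]
The choice $s=\lceil C\ln(2+t)\rceil$ completes the proof. \qed

\section{Triple Point: Upper Bound}

Now $h_x=1-P_x$ on every bond, where $P_x$ swaps the two spins. The cut chain is $x_0\le x\le L$, with $x_0=1-N_S-L$. We choose Pauli vectors with $\sigma^z_x=2n_x-1$.

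\emph{The carrier.} It consists of a spin $S$ and a counter $\xi\in\mathbb Z$, which is raised by the unitary $e^{i\phi}$. Put $\kappa=S+\frac12$ and
\[ \Lambda_x=(\vec S\cdot\vec\sigma_x+\tfrac12)/\kappa=\Pi_x^+-\Pi_x^-, \]
where $\Pi^\pm$ project on total spin $S\pm\frac12$. The part of $\kappa^2\Lambda_x\Lambda_{x+1}$ that is odd under the swap is $\frac i2\vec S\cdot(\vec\sigma_x\times\vec\sigma_{x+1})$. Since $iP_x\,\vec\sigma_x\times\vec\sigma_{x+1}=\vec\sigma_x-\vec\sigma_{x+1}$, we obtain
\begin{equation}\label{yb}
[h_x,\Lambda_x\Lambda_{x+1}]=(\Lambda_{x+1}-\Lambda_x)/\kappa,\qquad[h_x,\Lambda_x+\Lambda_{x+1}]=0 .
\end{equation}
Redefine $G=\cos\phi-i\Lambda\sin\phi$ and $M=-\kappa^{-1}\sin^2\!\phi\,\Lambda G$. This is the standard unitary Lax operator \cite{Faddeev}, used also in \cite{Takasan}, with its spectral parameter made conjugate to the counter. Equation (\ref{yb}) gives
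\begin{equation}\label{suth}
[h_x,G_xG_{x+1}]=G_xM_{x+1}-M_xG_{x+1}.
\end{equation}
For $\U=G_{x_0}\cdots G_L$ this telescopes to $K_{\rm out}\U=\U K_{\rm in}$, where
\[ K_{\rm in}=K-\kappa^{-1}\sin^2\!\phi\,\Lambda_L,\qquad K_{\rm out}=K-\kappa^{-1}\sin^2\!\phi\,\Lambda_{x_0}. \]

By (L1) we may evolve chain and carrier together with $K_{\rm in}$. Call their state $\Psi$. For $t\ge2$ set
\[ R=\lceil10+N_S+\kappa(1+\ln2\kappa)+t/\kappa\rceil . \]
The carrier starts with $S^z=-S$. The counter starts in a smooth wave packet supported in $|\phi-\pi/2|\le1/R$, with $\langle|\xi-L|\rangle\le CR$. The angle $\phi$ is conserved. Write $\Psi_x=G_{x+1}\cdots G_L\Psi$, and let $\langle\cdot\rangle_x$ be the expectation in $\Psi_x$.

\emph{The counter follows the position.} For any function $f$,
\begin{equation}\label{count}
G^\dagger f(\xi)G=\Pi^+f(\xi-1)+\Pi^-f(\xi+1).
\end{equation}
Thus $\xi-x$ rises by $2$ at each $\Pi^-$ event and is otherwise unchanged. We claim that up to time $t$
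\begin{equation}\label{gam}
\Gamma:=\sum_x\langle\Pi_x^-\rangle_x\le R .
\end{equation}
Up to a constant, $2\Gamma$ is the difference between the means of $\xi$ in $\U\Psi$ and in $\Psi$. These states evolve with $K_{\rm out}$ and $K_{\rm in}$. Since $\|[\sin^2\phi,f(\xi)]\|\le1$ for every $1$-Lipschitz $f$, we get $|\dot\Gamma|\le1/\kappa$. For the same reason $\langle|\xi-L|\rangle$ stays below $CR$ in $\Psi$.

At time zero the empty bath contributes nothing to $\Gamma$, and the system contributes at most $N_S$. At a site of the full bath, let $j=S+S^z$. Then $\Pi^-$ has mean $(2S-j)/2\kappa$, and $j$ rises by one with probability $\sin^2\!\phi\,(2S-j)(j+1)/\kappa^2$. As $\sin^2\phi\ge\frac12$, the mean of $\sum_{i=1}^j1/i$ rises by at least $\langle\Pi_x^-\rangle_x/\kappa$. The full bath therefore contributes at most $\kappa(1+\ln2\kappa)$, which proves (\ref{gam}).

Let $I$ project on $|\xi|\le2R$, and let $f$ be $\xi$ clipped to $[-2R-1,2R+1]$. Then (\ref{count}) gives $f-G^\dagger fG\ge I-2\Pi^-$. We sum this over $x$, both for $\Psi$ and for $\cos\phi\,\Psi$. Since $|\cos\phi|\le1/R$ on our states and $\phi$ commutes with the gates,
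\begin{equation}\label{win}
\sum_x\|I\Psi_x\|^2\le CR,\qquad\sum_x\|I\cos\phi\,\Psi_x\|^2\le C/R .
\end{equation}

Let $g(\xi)$ rise smoothly from $0$ for $\xi\le-R$ to $1$ for $\xi\ge R$, with $|g'|\le C/R$ and $|g''|\le C/R^2$. By (\ref{count}), the law of $\xi-x$ in $\Psi_x$ increases stochastically as $x$ decreases. Its first absolute moment is $O(R)$ in $\Psi$, and by (\ref{gam}) also in $\U\Psi$. We bound the probability of $\xi-x<R-x$ for $x>0$ using $\Psi$, and that of $\xi-x>|x|-R$ for $x\le0$ using $\U\Psi$. Summing these tails gives
\begin{equation}\label{pos}
\sum_x\langle|g-1_{x>0}|\rangle_x\le CR .
\end{equation}

\emph{A nearly conserved magnetization.} Write $A\circ B=(AB+BA)/2$. For $A=G$ or $M$, put $A^0=\sigma^z\circ A$ and $\tilde A=g\circ A^0$. Extend the tilde to products by the Leibniz rule, and define
\[ \Xi=\langle\U\Psi,\tilde\U\Psi\rangle=\sum_x\langle G_x^\dagger\tilde G_x\rangle_x . \]
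The gate conserves $S^z+\sigma^z/2$, so $G^\dagger G^0=\sigma^z+S^z-G^\dagger S^zG$. Consequently
\[ G^\dagger\tilde G=g\sigma^z+(gS^z-G^\dagger gS^zG)+I\,O(\kappa/R)\,I . \]
The bracket telescopes to $O(\kappa)$. With (\ref{win}) and (\ref{pos}) we find
\begin{equation}\label{xi}
\Xi=\sum_{x>0}\langle\sigma_x^z\rangle+O(R).
\end{equation}

It remains to bound $\dot\Xi$. Label two neighboring sites $1,2$. For $A,B\in\{G,M\}$ we have the identity
\[
\tilde A_1B_2+A_1\tilde B_2=g\circ\big[(\sigma_1^z+\sigma_2^z)\circ A_1B_2\big]+\tfrac12\big(A_1^0[g,B_2]-[g,A_1]B_2^0\big).
\]
Both $g$ and $\sigma^z_1+\sigma^z_2$ commute with the bond Hamiltonian. So in the tilde version of (\ref{suth}) the first terms cancel exactly, leaving a residue $\mathcal R_x$ made of the commutator terms. Those containing $M$ are $O(1/\kappa R)$. For the remaining one we use
\[
G^0=\sigma^z\cos\phi-i\,\frac{S^z+\sigma^z/2}{\kappa}\sin\phi,\qquad
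[g,G]=(i\sin\phi-\Lambda\cos\phi)\,g'+O(R^{-2}).
\]
The two terms containing $S^z$ and no factor $\cos\phi$ cancel, and
\[
G_1^0[g,G_2]-[g,G_1]G_2^0=\frac{\sigma_1^z-\sigma_2^z}{2\kappa}\sin^2\!\phi\,g'+O(1/R)\cos\phi+O(R^{-2}).
\]
All these terms are supported where $g$ varies, up to four shifts of $\xi$. As $R\ge\kappa$,
\[ \mathcal R_x=I\,O(1/\kappa R)\,I+I\,O(1/R)\,I\cos\phi . \]

Now telescope over the bonds. The boundary terms in which the tilde falls on a bulk gate are absorbed by $K_{\rm in}$ and $K_{\rm out}$, as for $\U$. The finitely many other boundary terms are $O(1/\kappa)$. Therefore
\[
\dot\Xi=i\langle\U\Psi,(K_{\rm out}\tilde\U-\tilde\U K_{\rm in})\Psi\rangle
=i\sum_x\langle\Psi_{x-1},\mathcal R_x\Psi_{x+1}\rangle+O(1/\kappa).
\]
By (\ref{win}) and the Cauchy--Schwarz inequality, $|\dot\Xi|\le C/\kappa$.

The coupling at site $L$ changes $N$ by $O(t/\kappa)$. Hence (\ref{xi}) gives $\Delta Z(t)\le C(R+t/\kappa)\le CR$. Taking $\kappa=\lceil\sqrt{t/\ln t}\rceil$ proves
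\begin{equation}
\Delta Z(t)\le C\big(N_S+\sqrt{t\ln t}\big),\qquad t\ge2 .
\end{equation}

\section{Triple Point: Lower Bound}

We show that the evolved state is an approximate eigenvector of a monodromy element, with an eigenvalue whose phase winds rapidly in the spectral parameter. Analyticity then forces many particles across the junction. This is a quantum counterpart of the scattering data of the classical wall \cite{GMI}.

Let $\psi=\psi(t)$ in the cut chain, with nothing attached. Fix a small absolute constant $\beta>0$ and set
\[ \theta=\sqrt{\beta\ln t/t},\qquad\ell=\lfloor t^{7/8}\rfloor . \]
We take $t$ large, and in particular $\ln t\ge N_S$. The constants below do not depend on $\beta$.

The carrier is now a spin $\frac12$, with states $|0\rangle,|1\rangle$ and no counter. Thus $\Lambda_x$ swaps it with site $x$. The gate is
\[ G_x(z)=\Pi_x^++z\Pi_x^-=b+(1-b)\Lambda_x,\qquad b=(1+z)/2 . \]
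It is unitary for $|z|=1$ and a contraction for $|z|\le1$. Let $\U_I(z)$ be the product of the gates in an interval $I$, ordered as before, and let $\bar\U_I(z)$ be the product in reverse order. Lower indices $00,01,\dots$ denote matrix elements in the carrier.

\emph{Two identities.} First, for every vector $\Psi$ and either order of the product,
\begin{equation}\label{sum}
\int_0^{2\pi}\frac{d\varphi}{2\pi}\,\frac{\|(\U_I(z)-1)\Psi\|^2}{|z-1|^2}\le\max(1,r)^{2|I|}\sum_{x\in I}\|\Pi_x^-\Psi\|^2,\qquad z=re^{i\varphi}.
\end{equation}
Indeed, $(\U_I-1)/(z-1)=\sum_x\U_{I\cap(-\infty,x)}\Pi_x^-$. For $|z|=1$, the cross term with $x<y$ is $\langle\Pi_x^-\Psi,G_x\cdots G_{y-1}\Pi_y^-\Psi\rangle$. This is a polynomial in $z$ that vanishes at $0$, so it averages to zero. The case $r\ne1$ follows from Parseval's identity, since the degree is less than $|I|$.

Second, the $2\times2$ adjugate in the carrier reverses products of gates, because entries at different sites commute. It maps $\Lambda_x$ to $1-\Lambda_x$, and hence $G_x(z)$ to $b\,G_x(z')$, where
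\[ z'=\frac{3-z}{1+z}=\frac1z+O(|z-1|^2). \]
This gives the crossing relations
\begin{equation}\label{cross}
\U_I(z)_{00}=b^{|I|}\bar\U_I(z')_{11},\qquad\U_I(z)_{01}=-b^{|I|}\bar\U_I(z')_{01}.
\end{equation}

We work in $\Omega=\{re^{i\varphi}:|\varphi|\le\theta,\ 1\le r\le1+\theta^2\}$. There $|z|$, $|z'|$ and $|b|$ are all $1+O(\theta^2)$. Every product of gates, and every power of $b$ that occurs, is therefore bounded by $t^{C\beta}$.

\emph{The eigenvalue.} By (\ref{yb}), $[h_x,G_xG_{x+1}]=(1-b)(G_{x+1}-G_x)$. For the product $\U$ over the whole chain, this telescopes to
\[ [K,\U]=(1-b)\big(\U_{(x_0,L]}-\U_{[x_0,L)}\big). \]
Put $A=\U_{00}$. On vectors with site $L$ empty and site $x_0$ occupied, the $00$ elements of the two products on the right equal $A/b$ and $A$. On such vectors
\[ [K,A]=\omega A,\qquad\omega=(1-b)^2/b=-\varphi^2/4+O(\theta^3). \]
By (L2) and Duhamel's formula, $A\psi=e^{i\omega t}e^{-iKt}A\psi_0$ up to an error exponentially small in $t$.

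In $\psi_0$, the empty bath leaves an empty carrier unchanged. The system changes the state by $O(N_S\theta)$. In the full bath a carrier that fills cannot empty again, so each site contributes a factor $b$. Hence, on $\Omega$,
\begin{equation}\label{eig}
b^{-L-N_S}A\psi=e^{i\omega t}\psi+O(t^{-1/4}).
\end{equation}

\emph{Removing the distant sites.} Write $\U=\U_1\U_2\U_3\U_4$ for the intervals $I_1=[x_0,-\ell]$, $I_2=(-\ell,0]$, $I_3=(0,\ell]$ and $I_4=(\ell,L]$. By Proposition~\ref{p1}, the mean numbers of holes in $I_1$ and of particles in $I_4$ are $O(t^{1/4}\ln t)$. Also,
\[ \|\Pi_x^-|0\rangle\psi\|^2=\tfrac12\langle n_x\rangle,\qquad\|\Pi_x^-|1\rangle\psi\|^2=\tfrac12\langle1-n_x\rangle . \]
Integrate (\ref{sum}) over $|r-1|\le C\theta^2$. The region $\Omega$ has area of order $\theta^3$, and the map $z\mapsto z'$ is injective with Jacobian close to one there. It follows that
\[ \|(\U_4(z)-1)|0\rangle\psi\|^2\quad\text{and}\quad\|(\bar\U_1(z')-1)|1\rangle\psi\|^2 \]
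have area means over $\Omega$ at most $C\theta\,t^{1/4+C\beta}\ln t\le t^{-1/4+C\beta}$.

In $A\psi=\sum_j(\U_1)_{0j}(\U_2\U_3\U_4)_{j0}\psi$ we may thus drop $\U_4$. We then commute $(\U_1)_{0j}$ through to $\psi$. By (\ref{cross}), $b^{-|I_1|}(\U_1)_{0j}\psi$ may be replaced by $\delta_{j0}\psi$. With (\ref{eig}) we obtain
\[ (\U_2\U_3)_{00}\psi=b^\ell e^{i\omega t}\psi \]
up to an error of mean norm at most $t^{-1/8+C\beta}$.

Only $2\ell$ gates remain. Replacing $z$ by $e^{i\varphi}$, and $b^\ell e^{i\omega t}$ by the phase $\eta=e^{i\ell\varphi/2-it\varphi^2/4}$, costs $O(\ell\theta^2+t\theta^3)$. For small $\beta$, the total error has mean at most $t^{-1/10}$ over $|\varphi|\le\theta$.

The remaining gates are now unitary, and unit vectors satisfy $\|v-v'\|^2=2-2\operatorname{Re}\langle v,v'\rangle$. Therefore
\[ \U_3|0\rangle\psi=\eta\,\U_2^\dagger|0\rangle\psi \]
with mean error at most $\sqrt2\,t^{-1/20}$. We take the inner product with $|0\rangle\psi$. By (\ref{cross}) and $\bar\U_2(1/z)=\U_2(z)^\dagger$, we have $(\U_2^\dagger)_{00}=e^{-i\ell\varphi/2}(\U_2)_{11}+O(\ell\theta^2)$. Define the entire functions
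\[ F_+(\varphi)=\langle\psi,\U_3(e^{i\varphi})_{00}\psi\rangle,\qquad F_-(\varphi)=\langle\psi,\U_2(e^{i\varphi})_{11}\psi\rangle , \]
and put $\mathcal F=F_+-e^{-it\varphi^2/4}F_-$. We have shown that
\begin{equation}\label{rh}
\frac1{2\theta}\int_{-\theta}^\theta|\mathcal F(\varphi)|\,d\varphi\le2t^{-1/20}.
\end{equation}

\emph{Analytic continuation.} In the upper half-plane $|F_\pm|\le1$. Hence $|\mathcal F|\le2t^{\beta/4}$ on the upper half-disc of radius $\theta$. Let $\mathcal D$ be the disc with center $p=\theta(i-1)/4$ and radius $\theta/8$. Seen from any point of $\mathcal D$, the harmonic measure of the half-disc gives the diameter a mass at least $c$, with density at most $C/\theta$. These constants are absolute by scaling. Subharmonicity of $\ln|\mathcal F|$, Jensen's inequality and (\ref{rh}) give
\[ \ln|\mathcal F|\le-\frac c{20}\ln t+\frac\beta4\ln t+C\le-\beta\ln t\quad\text{on }\mathcal D, \]
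for small $\beta$ and large $t$. On $\mathcal D$ we also have $|e^{-it\varphi^2/4}|\le t^{-\beta/128}$. Thus $|F_+|\le2t^{-\beta/128}$ there.

The function $\ln|(\varphi-p)/(\varphi-\bar p)|$ vanishes on the real axis. In the upper half-plane outside $\mathcal D$ it is harmonic and bounded below by an absolute constant. The maximum principle gives, in that region,
\[ \ln|F_+(\varphi)|\le c\beta\ln t\;\ln\left|\frac{\varphi-p}{\varphi-\bar p}\right| . \]
Put $\varphi=iy$ and let $y\downarrow0$ at fixed $t$. The last logarithm is $-4y/\theta+O(y^2)$. Expanding the gates to first order gives $F_+(iy)=1-\frac y2\sum_{x\in I_3}\langle n_x\rangle+O(y^2)$. Comparing the slopes,
\[ \langle N\rangle_t\ge\sum_{x\in I_3}\langle n_x\rangle_t\ge\frac{c\beta\ln t}{\theta}=c\sqrt{\beta\,t\ln t}. \]
Together with (L1), this completes the proof of Theorem~\ref{t2}. \qed

\section{Conclusion}

We have shown that a polarized bath with $|U_B|>J$ absorbs at most a logarithmically growing magnetization from the chain it drives. The diffusive and insulating regions proposed in Ref.~\cite{RMS} therefore share the long-time exponent $\delta=0$. The proof uses no property of the system other than its finite energy and its bounded coupling to the bath. At the triple point the transfer is of order $\sqrt{t\ln t}$, which establishes logarithmically enhanced diffusion for the quantum Heisenberg domain wall.

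Several questions remain open. We have not treated $|U_B|<J$. We do not know whether the logarithm in Theorem~\ref{t1} can be removed, or whether $\Delta Z/\sqrt{t\ln t}$ has a limit in Theorem~\ref{t2}. For $|U_B|=J$ and $U_S\ne U_B$ we have only the bound $\delta\le2/3$, and it would be interesting to learn whether an anisotropic system changes the isotropic law.

\end{document}
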